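\documentclass[prb]{revtex4}
\usepackage{amsmath,amssymb}
\def\Re{\mathop{\rm Re}}
\def\Im{\mathop{\rm Im}}
\def\tr{\mathop{\rm tr}}

\begin{document}

\title{Action-angle variables and global Hamiltonian flow of the DNLS equation with nonvanishing boundary values}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The symplectic form of the DNLS equation on a nonzero background is expressed exactly in action-angle variables, including dark and bright solitons, eigenvalues of any multiplicity, and a boundary term due to the phase jump. The flow is proved to exist for all time for every bounded initial value with five bounded derivatives, with no condition at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Complete integrability of a Hamiltonian system has two ingredients. The symplectic form must be canonical in action-angle variables, and the flow must exist for all time. For a field that does not vanish at infinity neither is automatic. The edges of the continuous spectrum may contribute to the Poisson structure\cite{FT,FT2}, and the conserved quantities may be infinite or may fail to control the field.

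For the derivative nonlinear Schr\"odinger (DNLS) equation with vanishing boundary values, the inverse scattering transform and the action-angle variables are classical\cite{KN,GIK}. Global existence for large data is recent, both on the line\cite{JLPS,BP,HKNV} and on the circle\cite{BP2}. With nonvanishing boundary values, the inverse scattering transform has been developed for simple and double eigenvalues\cite{KI,CL,ZY}. Cai and Huang\cite{CH} obtained action-angle variables in this case by a formal computation of Poisson brackets. They treated simple eigenvalues off the circle $|\zeta|=\rho$, which leaves out the dark and bright solitons, and they took the existence of the flow for granted. The strongest general result on the Cauchy problem known to us, due to Molinet and Tanaka\cite{MT}, allows rough data but is local in time. Global results for general bounded data have recently been obtained for the cubic NLS equation, by Kotani, Wang, Xu and Zhang\cite{KWXZ} in $W^{5,\infty}$ and by Klaus\cite{Kl} in the defocusing case, and for the KdV equation\cite{Wa}.

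Two results are proved here.

(i) For boundary values $\rho e^{\pm i\alpha/2}$ with $|\alpha|<\pi$, the symplectic form is given by eq.~(\ref{main}) at every potential without spectral singularities. These potentials form an open, dense and invariant set. The formula allows eigenvalues of any position and multiplicity, and contains a term proportional to $\tan(\alpha/2)$ that is absent from Ref.~\onlinecite{CH}.

(ii) Every initial value in $W^{n,\infty}(\mathbb R)$, $n\ge5$, has a unique global solution, and
\[
|u(x,t)|\le C(1+|t|)^{1+5/(n-3)} .
\]
No smallness, decay or spectral assumption is made. Step-like and almost periodic data are included, and the flow in (i) is complete.

For (i) we use the residue method of Krichever and Phong\cite{KP}, which Vaninsky\cite{Va} extended to scattering for the NLS equation. For (ii) we start from Weyl functions, as Kotani and his collaborators do\cite{Ko,KWXZ}, but we replace their tau function by a maximum principle, which gives the explicit bound. The nonanalytic cutoffs follow the $\bar\partial$ method\cite{MM}, and the symmetry we exploit is the one behind Zhou's vanishing lemma\cite{Zh,JLPS}.

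\section{Poisson bracket and symplectic form}

We write the equation as
\begin{equation}\label{dnls}
iu_t-u_{xx}+i(|u|^2u)_x=0 .
\end{equation}
Fix $u_\pm=\rho e^{\pm i\alpha/2}$ with $\rho>0$ and $|\alpha|<\pi$. The phase space $\cal M$ consists of the smooth $u$ for which $u-u_\pm$ and all its derivatives decrease rapidly as $x\to\pm\infty$. Tangent vectors $v,w$ are Schwartz functions, and $\delta$ is the differential on $\cal M$. For scalar or matrix one-forms, $(\beta\wedge\gamma)(v,w)=\beta(v)\gamma(w)-\beta(w)\gamma(v)$.

The bracket $\{u(x),\overline{u(y)}\}=\delta'(x-y)$ corresponds to the form
\begin{equation}
\Omega(v,w)=2\Re\int\bar v\,\partial^{-1}w\,dx,\qquad
\partial^{-1}=\frac12\Big(\int_{-\infty}^x-\int_x^\infty\Big).
\end{equation}
As in Ref.~\onlinecite{CH}, we pass to the moving frame by replacing $u(x,t)$ with $u(x+\rho^2t,t)$. Then (\ref{dnls}) becomes
\begin{equation}\label{ham}
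u_t=X=-\partial_x\frac{\delta H}{\delta\bar u},\qquad
H=\int\Big[\frac12(|u|^2-\rho^2)^2-\Im(\bar uu_x)\Big]dx .
\end{equation}
Since $\delta H/\delta\bar u=(|u|^2-\rho^2)u+iu_x$ is a Schwartz function, $\Omega(X,\cdot)=\delta H$.

Define $J=J_1+iJ_2$, up to a constant, by $\delta J(v)=\int v\,dx$. Then $\delta J(X)=0$, whereas in the original frame $\dot J=-\rho^2(u_+-u_-)$. Thus for $\alpha\ne0$ the moving frame is singled out by the conservation of $J$.

\section{Lax pair and scattering data}

Eq.~(\ref{dnls}) is the compatibility condition of $F_x=LF$ and $F_t=MF$, where
\begin{gather}
L=-i\lambda^2\sigma_3+\lambda U,\qquad U=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},\\
M=(2i\lambda^4+i\lambda^2|u|^2)\sigma_3-(2\lambda^3+\lambda|u|^2)U-i\lambda\sigma_3U_x .
\end{gather}
Put
\begin{equation}
\lambda=\tfrac12(\zeta+\rho^2\zeta^{-1}),\quad z=\lambda^2,\quad
k=\tfrac14(\zeta^2-\rho^4\zeta^{-2}),\quad
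E(u)=\begin{pmatrix}1&-iu/\zeta\\ i\bar u/\zeta&1\end{pmatrix}.
\end{equation}
The first quadrant of $\zeta$ is mapped conformally onto $\Pi=\{\Re\lambda>0\}\setminus[\rho,\infty)$, and $\Im k>0$ there. The arc $|\zeta|=\rho$ corresponds to the gap $0<z<\rho^2$. The rays $\zeta\in(\rho,\infty)\cup i(\rho,\infty)$ carry the continuous spectrum, and we parametrize them by
\[
z\in\Sigma=(-\infty,0)\cup(\rho^2,\infty).
\]

Let $L_\pm$ be the limits of $L$. The Jost solutions are fixed by
\begin{equation}
\Phi=(\phi,\tilde\phi)\sim E(u_-)e^{-ikx\sigma_3}\ \ (x\to-\infty),\qquad
\Psi=(\tilde\psi,\psi)\sim E(u_+)e^{-ikx\sigma_3}\ \ (x\to+\infty).
\end{equation}
On each half-line $e^{ikx}\phi$ solves a Volterra equation with kernel $e^{(L_\pm+ik)(x-y)}(L(y)-L_\pm)$, $y<x$, and $L_\pm+ik$ has the eigenvalues $0$ and $2ik$. The situation for $e^{-ikx}\psi$ is symmetric. Hence these two functions are analytic in the first quadrant, smooth up to its boundary for $\zeta\neq0$, and smooth in $u$. They grow at most polynomially in $x$, and are bounded in $x$ away from $\zeta=\rho$. Set $W=\det(\phi,\psi)$.

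The identity $\sigma_1\overline{L(\lambda)}\sigma_1=L(\bar\lambda)$ gives, with $\zeta^*=\rho^2/\bar\zeta$,
\begin{equation}\label{sym}
\phi(\zeta^*)=\frac{i\bar\zeta}{u_-}\sigma_1\overline{\phi(\zeta)},\qquad
\psi(\zeta^*)=-\frac{i\bar\zeta}{\bar u_+}\sigma_1\overline{\psi(\zeta)} .
\end{equation}
On $\Sigma$ let $\epsilon={\rm sgn}\,z$ and $\sigma=\left(\begin{smallmatrix}0&1\\ \epsilon&0\end{smallmatrix}\right)$. The map $Y\mapsto\sigma\bar Y\sigma^{-1}$ fixes $L$, $\Phi$ and $\Psi$. The monodromy matrix therefore has the form
\begin{equation}\label{T}
T=\Psi^{-1}\Phi=\begin{pmatrix}a&\epsilon\bar b\\ b&\bar a\end{pmatrix},\qquad
|a|^2-\epsilon|b|^2=1,\qquad W=(1-\rho^2\zeta^{-2})a .
\end{equation}

Near $\lambda=0$, that is $\zeta=i\rho$, both $L$ and $k$ are $O(\lambda)$. Up to errors $O(|\lambda|(1+|x|))$,
\begin{equation}\label{small}
e^{ikx}\phi=(1,\ \bar u_-/\rho)^T,\qquad e^{-ikx}\psi=(-u_+/\rho,\ 1)^T .
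\end{equation}
In particular $W(i\rho)=1+e^{i\alpha}\ne0$.

For large $\zeta$ we substitute $F=E(u)\hat F$ and obtain
\[
\hat F_x=\Big\{-ik\sigma_3+E^{-1}\big[i\lambda\zeta^{-1}(|u|^2-\rho^2)\sigma_3-E_x\big]\Big\}\hat F .
\]
Let $\nu(x)=\frac12\int_{-\infty}^x(|u|^2-\rho^2)dy$. The second term in braces equals $i\nu_x\sigma_3$, plus $\zeta^{-1}$ times a fixed Schwartz matrix, plus $O(\zeta^{-2})$ in $L^1$. Volterra iteration gives, uniformly in $x$ and in the closed quadrant,
\begin{equation}\label{large}
e^{ikx}\phi=(e^{i\nu},0)^T+O(\zeta^{-1}),\qquad
e^{-ikx}\psi=(0,e^{i\nu(\infty)-i\nu})^T+O(\zeta^{-1}).
\end{equation}
Thus $|W|\to1$. One integration by parts in the first iterate also shows that $b$ and $\delta b$ are $O(\zeta^{-2})$.

We call $u$ \emph{regular} if it has no spectral singularity, that is, if $a\ne0$ on $\Sigma$. By (\ref{T}) this restricts only the imaginary ray, and by (\ref{small}) and (\ref{large}) it is an open condition. It is also dense. Indeed, at a zero on that ray $\phi=b\psi$, and
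\[
\delta W(v)=\lambda\int\det(\delta U\phi,\psi)\,dx=\lambda b\int(v\psi_2^2-\bar v\psi_1^2)\,dx .
\]
This real-linear map is onto $\mathbb C$, because $|\psi_1|\ne|\psi_2|$ for large $x$. By compactness, one finite-dimensional space of perturbations $v$ suffices for all zeros on the ray. For small $v$, the set $W=0$ then has codimension two in the product of the ray and this space. Its projection to the space of perturbations has measure zero.

We allow $W(\rho)=0$, as happens for reflectionless potentials. In that case $|a|\ge1$ on the real ray forces $W'(\rho)\ne0$. A regular potential therefore has finitely many zeros of $W$ in $\Pi$.

\section{A two-form built from the Jost solutions}

Let $u$ be regular. For a fundamental matrix $Y$ of the first Lax equation put
\begin{equation}
\theta=Y^{-1}\delta Y,\qquad \mu[Y]=\tr(\theta_x\wedge\theta).
\end{equation}
Then $\theta_x=\lambda Y^{-1}\delta U\,Y$. If $\Lambda$ is independent of $x$, replacing $Y$ by $Y\Lambda$ changes $\theta$ into $\Lambda^{-1}\theta\Lambda+\Lambda^{-1}\delta\Lambda$. Hence
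\begin{equation}\label{gauge}
\mu[Y\Lambda]=\mu[Y]+\partial_x\tr(\theta\wedge\delta\Lambda\,\Lambda^{-1}).
\end{equation}

Now take $Y=(\phi,\psi)$ and define $\omega(\lambda)=\int\mu[Y]\,dx$. In this case $\theta_x=\left(\begin{smallmatrix}h&f\\ g&-h\end{smallmatrix}\right)$, where
\[
h_v=\frac\lambda W(v\phi_2\psi_2-\bar v\phi_1\psi_1),\quad
f_v=\frac\lambda W(v\psi_2^2-\bar v\psi_1^2),\quad
g_v=\frac\lambda W(\bar v\phi_1^2-v\phi_2^2).
\]
The first column of $\theta$ vanishes at $-\infty$ and the second at $+\infty$. Therefore
\begin{equation}\label{omega}
\omega(v,w)=4\int h_v\,\partial^{-1}h_w\,dx
+2\iint_{y<x}\big[f_v(x)g_w(y)-f_w(x)g_v(y)\big]dx\,dy .
\end{equation}
The only exponential factor here is $e^{2ik(x-y)}$, which is bounded. So $W^2\omega$ is analytic in $\Pi$ and continuous up to its boundary. The factors in (\ref{sym}) are constant on $\cal M$, so that $\omega(\bar\lambda)=\overline{\omega(\lambda)}$. We need the behaviour of $\omega$ at three points.

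At infinity, (\ref{large}) gives $h=O(1)$ and $\omega=O(\lambda^2)$. By dominated convergence, $\omega/\lambda^2\to0$ on every ray on which $\Im k\to\infty$.

At $\lambda=\rho$ the form is bounded if $W(\rho)\ne0$. Otherwise $\phi=c\psi$ there for some constant $c$, so $Wh=cWf$ and $Wg=-c^2Wf$. The two terms of $W^2\omega$ then cancel at $\lambda=\rho$. Since $W'(\rho)\neq0$, $|W|^2$ is comparable to $|\lambda-\rho|$. In both cases $\omega=o(|\lambda-\rho|^{-1})$.

At $\lambda=0$ we may replace $\phi,\psi$ by the constant vectors (\ref{small}), with an error $O(\lambda^3)$ in $\omega$. Writing $\int_{-\infty}^x=\partial^{-1}+\frac12\int$ turns (\ref{omega}) into
\[
2\int\tr\big[\theta_x(v)\,\partial^{-1}\theta_x(w)\big]dx
+\Big(\int f\,dx\wedge\int g\,dx\Big)(v,w).
\]
The first term is $2\lambda^2\Omega$. The second is
\[
\lambda^2\,\frac{\phi_1\psi_2+\phi_2\psi_1}{W}\,\delta J\wedge\delta\bar J
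=\lambda^2\,\frac{1-e^{i\alpha}}{1+e^{i\alpha}}\,\delta J\wedge\delta\bar J .
\]
Consequently
\begin{equation}\label{zero}
\omega=2\lambda^2\Big[\Omega-\tan\frac\alpha2\,\delta J_1\wedge\delta J_2\Big]+O(\lambda^3).
\end{equation}

Integrate $\omega\,d\lambda/\lambda^3=\omega\,dz/(2z^2)$ around $\Pi$. The large arcs and a small circle about $\rho$ contribute nothing in the limit. A small half circle about $0$ contributes $-2\pi i$ times the bracket in (\ref{zero}). By the reflection symmetry, the rest of the boundary contributes $i\int_\Sigma\Im\omega\,dz/z^2$. We thus obtain
\begin{equation}\label{res}
\Omega=\tan\frac\alpha2\,\delta J_1\wedge\delta J_2
+\frac1{2\pi}\int_\Sigma\Im\omega\,\frac{dz}{z^2}
-\sum_{\Pi}{\rm Res}\ \omega\,\frac{d\lambda}{\lambda^3}.
\end{equation}
If $W(\rho)=0$, the integral is understood as an improper one at $z=\rho^2$.

\section{Action-angle variables of the continuous spectrum}

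On $\Sigma$ we have $(\phi,\psi)=\Psi\Lambda$, where
\[
\Lambda=\begin{pmatrix}a&0\\ b&1\end{pmatrix},\qquad
\delta\Lambda\,\Lambda^{-1}=\frac1a\begin{pmatrix}\delta a&0\\ \delta b&0\end{pmatrix}.
\]
The form $\mu[\Psi]$ is real, because $\sigma\bar\Psi\sigma^{-1}=\Psi$. The matrix $\Psi^{-1}\delta\Psi$ tends to $0$ at $+\infty$ and to $-\delta T\,T^{-1}$ at $-\infty$. Eq.~(\ref{gauge}) then gives
\[
\Im\omega=\Im\tr(\delta T\,T^{-1}\wedge\delta\Lambda\,\Lambda^{-1})
=\epsilon\Im\big[\delta\ln a\wedge(b\,\delta\bar b-\bar b\,\delta b)+\delta\bar b\wedge\delta b\big].
\]
Now $b\,\delta\bar b-\bar b\,\delta b=-2i|b|^2\delta\arg b$ and $\delta\bar b\wedge\delta b=i\,\delta|b|^2\wedge\delta\arg b$. Using (\ref{T}), we find
\begin{equation}\label{jump}
\Im\omega=\delta\ln|a|^2\wedge\delta\arg b=-\frac{i\epsilon}{|a|^2}\,\delta\bar b\wedge\delta b .
\end{equation}
The last expression also holds where $b=0$, and gives the meaning of the middle one there. The integral in (\ref{res}) converges absolutely at infinity, and also at $z=0$, where $\Im\omega=O(|z|^{3/2})$ by (\ref{zero}). It equals $\int_\Sigma\delta Q\wedge\delta P\,dz$ with
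\begin{equation}\label{PQ}
P(z)=-\frac{\ln|a|^2}{2\pi z^2},\qquad Q(z)=\arg b .
\end{equation}

\section{Action-angle variables of the discrete spectrum}

Let $\lambda_j\in\Pi$ be a zero of $W$ of order $N_j$. Choose a component with $\psi_i(0,\lambda_j)\ne0$. For $\lambda$ near $\lambda_j$ and potentials near $u$, put
\[
B=\phi_i(0,\lambda)/\psi_i(0,\lambda),\qquad \chi=(\phi-B\psi)/W .
\]
At $x=0$ the components of $\chi$ are $0$ and $\pm1/\psi_i$. Thus $\chi$ is an analytic solution with $\det(\chi,\psi)=1$. Moreover $B\neq0$, and
\[
(\phi,\psi)=(\chi,\psi)\begin{pmatrix}W&0\\ B&1\end{pmatrix}.
\]

First let $v,w$ be supported in $(-x_1,x_1)$, and let $\theta$ now belong to $(\chi,\psi)$. It is analytic and traceless. By (\ref{gauge}), up to a function analytic at $\lambda_j$,
\[
\omega=W^{-1}\big[\theta_{11}\wedge\delta W+\theta_{12}\wedge\delta B\big]_{-x_1}^{x_1}.
\]
At $x_1$ we have $\delta\psi=0$, hence $\theta_{12}=0$ and $\theta_{11}=-\theta_{22}=0$. At $-x_1$ we have $\delta\phi=0$, hence $\theta\,(W,B)^T=-(\delta W,\delta B)^T$. Modulo $W$ this says that $\theta_{11}=\delta B/B$ and $\theta_{12}=-\delta W/B$. It follows that
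\begin{equation}\label{polar}
\omega=2\,\delta\ln W\wedge\delta\ln B+\mbox{analytic}.
\end{equation}
The polar parts of both sides are continuous in $v,w$, so (\ref{polar}) holds for all Schwartz variations.

Put $s=1/z$. Under a perturbation the zero splits into $s_1,\dots,s_{N_j}$, counted with multiplicity. Define $P_{jl}$ and $Q_{jl}$, $1\le l\le N_j$, by
\begin{equation}\label{PQd}
P_{jl}=\frac1l\sum_{i=1}^{N_j}s_i^{\,l},\qquad
\ln B=\sum_{l=1}^{N_j}Q_{jl}\,s^{l-1}+W\cdot(\mbox{analytic}).
\end{equation}
By Weierstrass division these are smooth functions of $u$, even where zeros collide. The last term of (\ref{PQd}) does not affect the polar part of (\ref{polar}). Varying $lP_{jl}=\frac1{2\pi i}\oint s^l\,d\ln W$ and integrating by parts, we get
\begin{equation}\label{dP}
\delta P_{jl}=-\frac1{2\pi i}\oint s^{l-1}\,\delta\ln W\,ds .
\end{equation}
Since $d\lambda/\lambda^3=-ds/2$, the zero contributes $\sum_l\delta Q_{jl}\wedge\delta P_{jl}$ to (\ref{res}).

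This proves our first result. \emph{At every regular $u\in\cal M$,}
\begin{equation}\label{main}
\Omega=\int_\Sigma\delta Q(z)\wedge\delta P(z)\,dz
+\sum_j\sum_{l=1}^{N_j}\delta Q_{jl}\wedge\delta P_{jl}
+\tan\frac\alpha2\ \delta J_1\wedge\delta J_2 .
\end{equation}

For a simple zero, where $\phi=b_j\psi$, the pair is $P_j=\lambda_j^{-2}$, $Q_j=\ln b_j$. This pair and (\ref{PQ}) agree with Ref.~\onlinecite{CH} up to normalization. By (\ref{sym}), zeros off the circle occur in pairs $\zeta_j,\zeta_j^*$ with complex conjugate contributions, so a breather has two real degrees of freedom. For a simple zero on the circle, $P_j$ is real and $b_j$ is imaginary. A dark or bright soliton thus has one degree of freedom, with angle $\ln|b_j|$.

No variable is missing. Suppose that $\delta b$ and all $\delta P_{jl}$, $\delta Q_{jl}$ vanish on $v$. Then (\ref{main}) gives $0=\Omega(v,w_x)=2\Re\int\bar vw\,dx$ for every Schwartz $w$, and so $v=0$.

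\section{Conserved quantities}

Let $u(t)\in\cal M$ solve (\ref{ham}). The second Lax matrix is now $M'=M+\rho^2L$, which tends to $-2zL_\pm$ at infinity. Comparison of asymptotics gives
\[
\phi_t=(M'-2izk)\phi,\qquad \psi_t=(M'+2izk)\psi ,
\]
and $\tilde\psi$ obeys the same equation as $\phi$. Hence
\begin{equation}\label{evol}
W_t=0,\qquad Q_t=-4zk,\qquad (\ln B)_t=-4izk\pmod W .
\end{equation}
Regularity and all the actions are conserved. The $Q_{jl}$ move with constant velocities, namely the coefficients of the polynomial in $s$ that interpolates $-4izk$ at $s_1,\dots,s_{N_j}$.

Insert (\ref{evol}) and $\delta J(X)=0$ into $\delta H=\Omega(X,\cdot)$. By (\ref{dP}), the discrete part is the differential of the sum, over the zeros, of a primitive of
\[
-4izk\,ds=4i\,d\big[k-\rho^2\ln(\zeta/\rho)\big].
\]
On the set of regular potentials with $W(\rho)\ne0$ we therefore have, up to a locally constant term,
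\begin{equation}
H=-4\int_\Sigma zk\,P(z)\,dz+4\sum_jN_j\big(\rho^2\arg\zeta_j-\Im k_j\big).
\end{equation}

\section{Riccati equation for bounded potentials}

It remains to show that the solution exists for all time. We return to (\ref{dnls}) and drop the boundary condition.

We use one known fact: a Schwartz initial value has a global solution that is Schwartz locally uniformly in time. This follows from Refs.~\onlinecite{JLPS,HO}, as noted in the introduction of Ref.~\onlinecite{HKV}; the unknown there is $\bar u$. Let $u$ be such a solution, and fix $n\ge5$ and $t\in\mathbb R$. Constants $C$, $C_0$, $C_1$ and the symbol $O$ will depend only on $n$ and an upper bound for $\|u(0)\|_{W^{n,\infty}}$. The symbol $O_u$ may depend on the whole solution and on $t$. We write $f^\sharp(\lambda)=\overline{f(\bar\lambda)}$.

The ratio $r=F_1/F_2$ obeys $r_x=\lambda u-2izr-\lambda\bar ur^2$. Its formal solution $\sum q_j\lambda^{-2j-1}$ is given by
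\begin{equation}\label{rec}
q_0=-\frac i2u,\qquad q_{j+1}=\frac i2\Big(\partial_xq_j+\bar u\sum_{l=0}^jq_lq_{j-l}\Big).
\end{equation}
Put $q=\sum_{j<n}q_j\lambda^{-2j-1}$ and $r=q+d$. Then
\begin{equation}\label{deq}
d_x=cd+e-\lambda\bar ud^2,\qquad c=-2iz-2\lambda\bar uq ,
\end{equation}
where $e=\lambda u-2izq-\lambda\bar uq^2-q_x$.

At time zero and for large $\lambda$ we have $e=O(\lambda^{1-2n})$. The equations for $q$ and $q^\sharp$ give
\[
\lambda(\bar uq+uq^\sharp)=-\partial_x\ln(1-qq^\sharp)+O(\lambda^{-2n}).
\]
On the other hand, $\lambda(\bar uq-uq^\sharp)=2i\sum_{j<n}\Im(\bar uq_j)z^{-j}$ has real part $O(|\Im z|\,|z|^{-2})$. Adding these, we find
\[
\Re\int_y^xc=\big[2\Im z+O(|\Im z|\,|z|^{-2}+|\lambda|^{-2n})\big](x-y)+O(\lambda^{-2}).
\]
Consider the region
\begin{equation}\label{region}
|\lambda|>C_0,\qquad |\Im z|>C_0|\lambda|^{1-n},
\end{equation}
with $C_0$ large, and write (\ref{deq}) as
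\begin{equation}\label{inteq}
d(x)=\int_{\pm\infty}^x\exp\Big(\int_y^xc\Big)\,(e-\lambda\bar ud^2)(y)\,dy,\qquad \pm\Im z>0 .
\end{equation}
The exponential is at most $2\exp(-|\Im z||x-y|)$ in modulus. So the right side maps the ball
\begin{equation}\label{dbound}
\sup_x|d|\le C|\lambda|^{1-2n}/|\Im z|
\end{equation}
into itself, with Lipschitz constant $O(C_0^{-2})$. Its fixed point is analytic and odd in $\lambda$. The corresponding solution $(r,1)^T\exp\int(-c/2+\lambda\bar ud)\,dx$ of the first Lax equation decays exponentially at $\pm\infty$. Since Wronskians are constant, this decay characterizes $r$.

We also need a qualitative statement for all times between $0$ and $t$. Because $u$ is Schwartz, the $L^1$ norms of $c+2iz$ and $e$ are $O_u(1)$ and $O_u(\lambda^{1-2n})$. Thus (\ref{inteq}) is a contraction for all sufficiently large $\lambda$ with $\Im z\neq0$, and $d=O_u(\lambda^{1-2n})$. Any larger $n$ may be used in this argument, and it yields the same decaying solution. Hence $r\sim\sum q_j\lambda^{-2j-1}$ to all orders, uniformly for $\Im z\ne0$ and for these times.

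Fix $x$. Let $S(\lambda)$ be the value at time $t$ of the solution of $S_t=MS$ that equals $I$ at time zero. It is entire in $\lambda$. It is unitary for imaginary $\lambda$, where $M$ is skew-Hermitian. Since $M$ is bounded in $x$, the second Lax equation carries decaying solutions into decaying solutions. Therefore
\begin{equation}\label{SZ}
S\,Z(0)=Z(t)\begin{pmatrix}e^{\gamma^\sharp}&0\\0&e^{\gamma}\end{pmatrix},\qquad
Z=\begin{pmatrix}1&r\\ r^\sharp&1\end{pmatrix},\qquad
\gamma=\int_0^t(M_{21}r+M_{22})\,dt' .
\end{equation}
By (\ref{rec}), $\gamma$ has a full expansion that begins with $-2i\lambda^4t+i\beta+O_u(\lambda^{-2})$. Here $\beta=\int_0^t[\frac34|u|^4-\Im(\bar uu_x)]dt'$ is real.

\section{Maximum principle in the spectral parameter}

Let $\eta$ be smooth and even, with $0\le\eta\le1$, $\eta=0$ on $[-1,1]$ and $\eta=1$ outside $(-2,2)$. Put $\tau=1+|t|$ and $R=C_1\tau^{1/(n-3)}$. With $q$ and $d$ taken at time zero, define
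\begin{gather}
p=\eta\Big(\frac{|\lambda|}R\Big)\big[q+\eta(\tau\Im\lambda^4)\,d\big],\qquad
\Theta=2t\lambda^4\,\eta\Big(\frac{|\lambda|}{2R}\Big),\nonumber\\
G=\begin{pmatrix}1&p\\ p^\sharp&1\end{pmatrix},\qquad m=S\,G\,e^{-i\Theta\sigma_3}.
\end{gather}
If $|\lambda|\ge R/2$ and $\tau|\Im\lambda^4|\ge\frac12$, then $|\Im z|\ge(4\tau|\lambda|^2)^{-1}$. For large $C_1$ such points lie in (\ref{region}), and (\ref{dbound}) gives $|d|\le C\tau|\lambda|^{3-2n}$. So $m$ is smooth and invertible on all of $\mathbb C$, and $|p|\le\min(\frac12,C/|\lambda|)$. By Cauchy's estimates, each $\lambda$- or $\bar\lambda$-derivative of $\eta(\tau\Im\lambda^4)d$ costs at most a factor $C\tau|\lambda|^3$.

In this section $\partial=\partial_\lambda$ and $\bar\partial=\partial_{\bar\lambda}$. Since $S$ is entire,
\begin{equation}
\bar\partial m=mA,\qquad
A=e^{i\Theta\sigma_3}G^{-1}(\bar\partial G)e^{-i\Theta\sigma_3}-i(\bar\partial\Theta)\sigma_3 .
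\end{equation}
The matrix $A$ involves only $t$ and the initial value. It is supported in the union of
\[
{\cal A}=\{R\le|\lambda|\le4R\},\qquad
{\cal S}=\{|\lambda|\ge R,\ \tau|\Im\lambda^4|\le2\}.
\]
The set $\cal S$ meets the circle $|\lambda|=\varrho$ in arcs of total length $O(\tau^{-1}\varrho^{-3})$, and $|\Im\Theta|\le4$ on $\cal S$.

Split $A=A_1+A_2+A_3$, according as $\bar\partial$ falls on $\eta(|\lambda|/R)$, on $\eta(\tau\Im\lambda^4)$, or on $\Theta$. Using $\tau^2|\lambda|^{6-2n}\le C$ for $|\lambda|\ge R$, we obtain the following bounds and supports:
\[
\begin{array}{lll}
\|A_1\|\le CR^{-2},&\|\nabla A_1\|\le CR^{-1},&R\le|\lambda|\le2R,\\[2pt]
\|A_2\|\le C\tau^2|\lambda|^{6-2n},\quad&\|\nabla A_2\|\le C\tau^3|\lambda|^{9-2n},\quad&\lambda\in{\cal S},\\[2pt]
\|A_3\|\le C\tau R^3,&\|\nabla A_3\|\le C\tau R^2,&2R\le|\lambda|\le4R .
\end{array}
\]
Let $K=\partial A+(\partial A)^\dagger+[A,A^\dagger]$. Since $A_3$ is diagonal, $[A_3,A_3^\dagger]=0$. Hence
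\[
\|K\|\le C\tau R^2\,1_{\cal A}+C\tau^3|\lambda|^{9-2n}\,1_{\cal S}.
\]
Because $n\ge5$, this implies
\begin{equation}\label{Kint}
\int|\lambda|\,\|K\|\,d^2\lambda\le C\tau R^5,\qquad
\sup|\lambda|\,\|K\|\le C(\tau R^3+\tau^3).
\end{equation}

Next we find the behaviour of $m$ at infinity. For large $\lambda$, the matrix $Z(0)^{-1}G-I$ vanishes outside $\cal S$. On $\cal S$ it is $O_u(\lambda^{-2n-1})$, and $e^{\pm i\Theta}$ is bounded there. So (\ref{SZ}) gives
\begin{equation}\label{mexp}
m=Z(t)\begin{pmatrix}e^{\gamma^\sharp-i\Theta}&0\\0&e^{\gamma+i\Theta}\end{pmatrix}+O_u(\lambda^{-2n-1})
=\sum_{l=0}^{2n}\frac{m_l}{\lambda^l}+O_u(\lambda^{-2n-1}).
\end{equation}
By continuity the expansion holds on the axes too. Its first coefficients are
\[
m_0=e^{-i\beta\sigma_3},\qquad m_1=Vm_0,\qquad
V=\frac12\begin{pmatrix}0&-iu(x,t)\\ i\bar u(x,t)&0\end{pmatrix}.
\]

Let $\xi$ be a unit row vector. Put $\Xi=\xi m$ and $D\Xi=\partial\Xi+\Xi A^\dagger$. From $\bar\partial\Xi=\Xi A$ we get
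\[
\partial|\Xi|^2=(D\Xi)\,\Xi^\dagger,\qquad
\bar\partial\partial|\Xi|^2=|D\Xi|^2+\Xi K\Xi^\dagger .
\]
The Cauchy--Schwarz inequality now yields the usual curvature inequality for a holomorphic section,
\begin{equation}
\Delta w\ge-2\|K\|,\qquad w=\ln|\Xi| .
\end{equation}
By (\ref{mexp}), $w\to0$ at infinity. On the imaginary axis $S$ is unitary, $\Theta$ is real and $p^\sharp=-\bar p$. Thus $w=\frac12\ln(1+|p|^2)$ there, which is nonnegative, bounded, and has integral $O(1/R)$. The maximum principle in $\Re\lambda>0$ gives
\begin{equation}\label{max}
w(\lambda)\le\frac{\Re\lambda}\pi\int\frac{w(iy)\,dy}{|\lambda-iy|^2}
+\frac1\pi\int_{\Re\lambda'>0}\ln\Big|\frac{\lambda+\bar\lambda'}{\lambda-\lambda'}\Big|\ \|K(\lambda')\|\,d^2\lambda' .
\end{equation}
We use this inequality twice.

First, the logarithm is at most $2\Re\lambda\Re\lambda'/|\lambda-\lambda'|^2$. Let $\lambda\to\infty$ along $\arg\lambda=\pi/8$. Its distance from ${\cal A}\cup{\cal S}\cup i\mathbb R$ is then at least a fixed multiple of $|\lambda|$. By (\ref{Kint}), $w\le C\tau R^5\Re\lambda/|\lambda|^2$. Choose $\xi$ with $\xi V=\frac12|u(x,t)|\,\xi$. Then (\ref{mexp}) gives
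\[
w=\frac{|u(x,t)|}{2}\,\frac{\Re\lambda}{|\lambda|^2}+O_u(\lambda^{-2}).
\]
The term $O_u$ drops out in the limit, and we conclude that
\begin{equation}\label{amp}
|u(x,t)|\le C\tau R^5\le C(1+|t|)^{1+5/(n-3)} .
\end{equation}

Second, the logarithm is at most $2|\lambda'|/|\lambda-\lambda'|$. By (\ref{Kint}), the right side of (\ref{max}) is bounded uniformly in $\lambda$ and $\xi$. Since $m(-\lambda)=\sigma_3m(\lambda)\sigma_3$, we obtain $\|m\|\le C(\tau)$ on $\mathbb C$. Here $C(\tau)$ depends also on $\tau$ and is locally bounded in it. Stokes' formula and (\ref{mexp}) give
\[
m_l=\frac1\pi\int\lambda^{l-1}mA\,d^2\lambda,\qquad 1\le l\le2n-5 ,
\]
and the bounds on $A$ show that $\|m_l\|\le C(\tau)$. By (\ref{mexp}), $r(t)=m_{12}/m_{22}+O_u(\lambda^{-2n-1})$, and $m_0$ is unitary. So $|q_j(x,t)|\le C(\tau)$ for $j\le n-3$. By (\ref{rec}), $q_j$ equals $-(i/2)^{j+1}\partial_x^ju$ plus a polynomial in lower derivatives. Since $x$ was arbitrary, induction on $j$ gives
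\begin{equation}\label{der}
\|u(t)\|_{W^{n-3,\infty}}\le C(\tau).
\end{equation}

\section{Completeness of the flow}

Let $u_0\in W^{n,\infty}$ with $n\ge5$. By mollifying and cutting off, we obtain Schwartz functions that are bounded in $W^{n,\infty}$ and converge locally uniformly to $u_0$. Their solutions satisfy (\ref{amp}) and (\ref{der}) uniformly. By (\ref{dnls}), their time derivatives are uniformly bounded on finite time intervals. The Arzel\`a--Ascoli theorem gives a subsequence converging locally uniformly to a global solution with initial value $u_0$ and the same bounds.

Now let $u,\tilde u$ be two solutions that are bounded in $W^{N,\infty}$, $N\ge1$, on a finite time interval. Constants may now depend on these bounds and on the interval. The difference $v=u-\tilde u$ satisfies
\[
v_t=-iv_{xx}-(c_1v+c_2\bar v)_x,\qquad c_1=|u|^2+|\tilde u|^2,\quad c_2=u\tilde u .
\]
For $x_0\in\mathbb R$ and $\ell\ge1$, put $\eta_\ell(x)=1-\eta((x-x_0)/\ell)$ and
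\[
{\cal E}_j=\sum_{i\le j}\int\eta_\ell^{2(N+1-j)}|\partial_x^iv|^2dx,\qquad 0\le j\le N .
\]
For $j<N$ we may differentiate ${\cal E}_j$ in time, because $\partial_x^jv\in L^\infty_tH^1_{\rm loc}$ and $\partial_x^jv_t\in L^\infty_tH^{-1}_{\rm loc}$. Since $c_1$ is real, the top-order nonlinear terms are $c_1\partial_x|\partial_x^iv|^2$ and $\Re[c_2\partial_x(\partial_x^i\bar v)^2]$. After integration by parts they are $O({\cal E}_j)$, as are the lower-order terms. The dispersive term contributes $O(\ell^{-1}{\cal E}_j^{1/2}{\cal E}_{j+1}^{1/2})$. Thus
\[
|\dot{\cal E}_j|\le C{\cal E}_j+C\ell^{-2}{\cal E}_{j+1}.
\]
We also have ${\cal E}_j\le{\cal E}_N\le C\ell$. Gronwall's inequality and downward induction on $j$ give
\begin{equation}\label{loc}
{\cal E}_j(t)\le C{\cal E}_N(0)+C\ell^{1-2(N-j)} .
\end{equation}

Three consequences follow. Taking $N=1$, $j=0$ and $\ell\to\infty$ proves uniqueness. Taking the supremum over $x_0$, with $\ell$ large, proves that the flow is continuous on the space $C_b^\infty$ of functions with all derivatives bounded. Taking $\ell=|x_0|/4$ and $N$ large shows that, for two solutions in $C_b^\infty$, rapid decrease of $v$ and its derivatives at either end of the line persists in time.

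This proves our second result. \emph{For every $u_0\in W^{n,\infty}(\mathbb R)$, $n\ge5$, eq.~(\ref{dnls}) has a global solution satisfying (\ref{amp}) and (\ref{der}). It is unique in $L^\infty_{\rm loc}(\mathbb R;W^{1,\infty})$. The flow is continuous on $C_b^\infty$, and it preserves rapid convergence, at either end, to any other solution in $C_b^\infty$.}

Constants are solutions, so any pair of boundary values is preserved, even with $|u_+|\neq|u_-|$. The flow is continuous and commutes with translations, so it also preserves almost periodicity in $x$ within $C_b^\infty$.

In particular, the Hamiltonian flow (\ref{ham}) is complete on $\cal M$. On the open dense set of regular potentials the symplectic form is (\ref{main}), and the linear motion (\ref{evol}) holds for all real $t$. The phase jump $\alpha=\pi$ and potentials with spectral singularities are covered by the existence theorem but not by (\ref{main}). We have not described the range of the scattering map, and we do not claim that the exponent in (\ref{amp}) is optimal.

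\end{document}
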